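\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Blow-up for supercritical ZK equations]{Stable self-similar blow-up for slightly $L^2$-supercritical Zakharov--Kuznetsov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generalized Zakharov--Kuznetsov equation $\partial_tu+\partial_x(\Delta u+|u|^{p-1}u)=0$ in dimensions $d=2,3$, for $p$ slightly larger than $1+4/d$. We exhibit an open set of $H^1$ data whose solutions blow up in finite time, at a finite point, with the self-similar rate. This set contains the multiples $AQ$ of the ground state for all $A>1$ close to $1$, so the solitary wave is unstable by blow-up. The proof uses no numerical input.
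\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $d\in\{2,3\}$ and write $z=(x,y)\in\R\times\R^{d-1}$. The generalized Zakharov--Kuznetsov (gZK) equation is
\begin{equation}\label{ZK}
\begin{cases}
\partial_tu+\partial_x\big(\Delta u+f(u)\big)=0,\qquad f(u)=|u|^{p-1}u,\\
u(0)=u_0\in H^1(\R^d).
\end{cases}
\end{equation}
Throughout, $p$ is slightly larger than $p_*=1+\frac4d$. For such $p$ the problem is locally well-posed in $H^1$, and if the maximal time $T$ is finite then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$ (Appendix B). The flow preserves the mass and the energy
$$M(u)=\int u^2,\qquad E(u)=\int\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1}.$$
It commutes with the scaling $u\mapsto\lambda^au(\lambda^3t,\lambda z)$, which is an isometry of $\dot H^\sigma$, where
$$a=\frac2{p-1},\qquad\sigma=\frac d2-a\sim p-p_*.$$
Thus $p>p_*$ is the $L^2$-supercritical range. The ground state $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. It gives the solitary wave $Q(x-t,y)$.

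\subsection{On the blow-up problem}
No virial argument of Glassey type is known for equations of KdV type, and blow-up has to be obtained by following the dynamics.

Consider first $d=1$, the gKdV equation. The critical case $p=5$ is well understood near the ground state, see Martel, Merle and Rapha\"el \cite{MMR} and the references there. For $p$ slightly above $5$, Koch \cite{Koch} found exact self-similar profiles by studying an ordinary differential equation. Starting from them, Lan \cite{Lan} constructed an open set of $H^1$ data blowing up at the self-similar rate. The analogous result for the Schr\"odinger equation is due to Merle, Rapha\"el and Szeftel \cite{MRS}.

For $d\ge2$, the blow-up results in the literature concern the critical case $d=2$, $p=3$. Farah, Holmer, Roudenko and Yang \cite{FHRY} proved blow-up in finite or infinite time. Finite time blow-up was obtained by Chen, Lan and Yuan \cite{CLY} and by Bozgan, Ghoul, Masmoudi and Yang \cite{BGMY}; see also \cite{LY,Inf}. The analysis near the ground state rests on a virial coercivity property whose proof requires numerical sign checks \cite{FHRY,HR}. The critical case in dimension three has been studied formally and numerically in \cite{KRS3}.

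In the supercritical case, de Bouard \cite{dB} proved that $Q$ is orbitally unstable (see also \cite{FHR}), which leaves open what the unstable solutions do. On the basis of simulations, Klein, Roudenko and Stoilov \cite[Conjecture 3]{KRS} conjectured that the two-dimensional supercritical equation exhibits blow-up in finite time, at a finite location, on the scale $(T-t)^{1/3}$. We prove that this occurs, and is stable, for $p$ close to $p_*$ in both dimensions.

\subsection{Statement of the result}
Let $Q_*$ be the ground state for $p=p_*$, and set
\begin{equation}\label{bc}
\Theta(y)=\int_\R\Big(\frac d2Q_*+z\cdot\nabla Q_*\Big)dx,\qquad
b_c=\frac{2\sigma\|Q_*\|_{L^2}^2}{\|\Theta\|_{H^{-1}(\R^{d-1})}^2}.
\end{equation}
Here $\Theta\ne0$, because $\int\Theta=-\frac d2\int Q_*$.

\begin{theorem}[Stable blow-up at the self-similar rate]\label{MT}
Let $d\in\{2,3\}$ and let $K$ be any sufficiently large constant. There are $p^*>p_*$ and $C>0$ with the following property. For every $p\in(p_*,p^*)$ there is an explicit open set $\mathcal O_p\subset H^1(\R^d)$, with
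$$AQ\in\mathcal O_p\quad\text{for all }1<A<1+K\sigma,$$
such that every solution of \eqref{ZK} with $u_0\in\mathcal O_p$ blows up at a finite time $T$. On $[0,T)$ it can be written as
\begin{equation}\label{dec}
u(t,z)=\frac1{\lambda(t)^a}\big[Q+\e(t)\big]\Big(\frac{z-Z(t)}{\lambda(t)}\Big),
\end{equation}
with $\|\nabla\e(t)\|_{L^2}^2+\|\e(t)\|_{L^{p+1}}^{p+1}\le C\sigma$. Moreover:
\begin{enumerate}
\item $Z(t)$ has a limit $Z(T)\in\R^d$ as $t\to T$.
\item For $t$ close to $T$,
\begin{equation}\label{rate}
\bigg|\frac{\lambda(t)}{\sqrt[3]{3b_c(T-t)}}-1\bigg|\le C\sigma^{1/13}.
\end{equation}
\item As $t\to T$, $u(t)$ converges to some $u^*$ in $H^r$ for every $r<\sigma$.
\item There is $C_p>0$ such that for all small $\rho>0$,
\begin{equation}\label{sing}
C_p^{-1}\le\frac1{\rho^{2\sigma}}\int_{|z-Z(T)|<\rho}|u^*|^2\le C_p.
\end{equation}
In particular $u^*$ belongs neither to $L^{d/a}$ nor to $\dot H^\sigma$.
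\end{enumerate}
\end{theorem}

\begin{remark}
The threshold $A=1$ is sharp. For $0<A<1$ the solution is global, by the usual argument based on the sharp Gagliardo--Nirenberg inequality (see \cite{FLP}).
\end{remark}

\begin{remark}
To our knowledge, no finite time blow-up solution was known for these exponents, and blow-up at a point with the self-similar rate was not known for any gZK equation with $d\ge2$.
\end{remark}

\begin{remark}
The conjecture in \cite{KRS} is stated for large data and all supercritical powers, in particular $p=4$. It also predicts convergence to a stationary profile in rescaled variables. We do not prove these parts. As in \cite{Lan,MRS}, our result is perturbative in $p$, and we show that the rescaled solution is trapped, not that it converges.
\end{remark}

\subsection{Notation}
The $L^2$ scalar product is $(\cdot,\cdot)$ and $e_1=(1,0)\in\R\times\R^{d-1}$. We set
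$$\Lambda=a+z\cdot\nabla,\quad\Lambda_*=\tfrac d2+z\cdot\nabla,\quad W=p_*Q_*^{p_*-1},\quad L=-\Delta+1-W,\quad\A=\partial_xL.$$
Then $(\Lambda g,h)=-(g,\Lambda h+2\sigma h)$ and $(\Lambda_*Q_*,Q_*)=0$. We recall from \cite{Kw,W} that
\begin{equation}\label{Lfacts}
\begin{gathered}
\ker L=\operatorname{span}(\partial_1Q_*,\dots,\partial_dQ_*),\qquad L\Lambda_*Q_*=-2Q_*,\\
(Lg,g)\ge0\quad\text{if }g\in H^1,\ (g,Q_*)=0.
\end{gathered}
\end{equation}
The function $Q_*$ and its derivatives are $O(e^{-|z|})$. By \eqref{Lfacts} and the implicit function theorem,
$$|\partial^\alpha(Q-Q_*)|\lesssim\sigma e^{-3|z|/4}\qquad(|\alpha|\le2).$$
We fix $\mu=\frac1{200}$ and use the norms $\|g\|_{X^k}=\|e^{\mu x}g\|_{H^k}$, with $X=X^0$. Unless stated otherwise, implicit constants depend only on $d$ and $K$, and $\sigma$ is small in terms of them.

\subsection{Strategy of the proof}
We build on the main idea of \cite{Lan}. The equation is treated as a perturbation of the critical one, and the collapse speed is trapped near a value of order $\sigma$. The $L^2$ norm of the error grows under rescaling and cannot be used. It is replaced by a localized energy, which is subcritical and almost monotone, and which makes the error extremely small ahead of the core. In dimension $d\ge2$ there is no exact profile to start from, and the radiation also spreads transversally, so we implement this idea differently.

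\subsubsection{Derivation of the law}
In the time $s$ given by $ds/dt=\lambda^{-3}$, we expect $\e\approx bP$ near the origin, where $b\approx-\lambda_s/\lambda$ and $\A P=\Lambda_*Q_*$. The rescaled mass of the core grows at the rate $2\sigma b\|Q\|_{L^2}^2$. The function $P$ does not decay as $x\to-\infty$, and this tail removes mass at the rate $b^2\|\Theta\|_{H^{-1}}^2$. The balance is the logistic equation
\begin{equation}\label{law}
b_s=\theta\,b\,(b_c-b),\qquad\theta=2\|\Theta\|_{H^{-1}}^2/\|\Theta\|_{L^2}^2.
\end{equation}
For $\sigma=0$ this is the critical law of \cite{CLY,KRS3}. For $\sigma>0$ it connects the solitary wave $b=0$ to the self-similar regime $b=b_c$. Our error terms in \eqref{law} are proportional to $b$, so we can follow the whole connection.

\subsubsection{Decomposition and modulation equations (Sections 2 and 3)}
We cut $\e$ off at distance $\sigma^{-3/4}$. Instead of a virial estimate, we use the exponential decay of the critical linearized flow in $X$, in the manner of Pego and Weinstein \cite{PW}. The required spectral information is proved in Appendix A.

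\subsubsection{Monotonicity and the scale invariant norm (Sections 4 and 5)}
The errors due to the cut-off are controlled by the localized energy. This energy is coercive as long as a scale invariant norm of Besov type is small. That norm involves only linear averages of $\e$, so it can be estimated directly from the equation. This step replaces the Strichartz argument of \cite{Lan}.

\subsubsection{End of the proof (Section 6)}
These estimates close a bootstrap argument, and Theorem \ref{MT} follows by integrating the modulation equations.

\section{The blow-up set of initial data}

\subsection{The first order profile and the linearized flow}
The following profile was introduced for $d=2$ in \cite{BGMY,CLY}, after \cite{MMR}. See \cite{KRS3} for the formal computation in any dimension.

\begin{lemma}\label{LP}
There is a smooth function $P$, even in $y$, such that
$$\A P=\Lambda_*Q_*,\qquad(P,\nabla Q_*)=0,\qquad|\partial^\alpha P|\lesssim_\alpha e^{-(|y|+\max(x,0))/2}.$$
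It satisfies
\begin{equation}\label{Pid}
(P,Q_*)=\tfrac14\|\Theta\|_{L^2}^2,\qquad(P,\Lambda_*Q_*)+\tfrac12(\partial_xW,P^2)=-\tfrac12\|\Theta\|_{H^{-1}}^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $J=-\int_x^\infty\Lambda_*Q_*\,dx'$ and $P_\infty=-(1-\Delta_y)^{-1}\Theta$. Let $j(x)$ be smooth, equal to $1$ for $x<-1$ and to $0$ for $x>0$. The function $J-L(jP_\infty)$ is even in $y$ and is $O(e^{-9|z|/10})$ with its derivatives. It is orthogonal to $\nabla Q_*$, by parity and because $(J,\partial_xQ_*)=-(\Lambda_*Q_*,Q_*)=0$. Hence it equals $L\tilde P$, where $\tilde P$ is even in $y$ and is $O(e^{-3|z|/4})$ with its derivatives. We take $P=jP_\infty+\tilde P$, corrected by a multiple of $\partial_xQ_*$.

Then $(P,Q_*)=-\frac12(LP,\Lambda_*Q_*)=-\frac12(J,\partial_xJ)=\frac14\|\Theta\|_{L^2}^2$. Integrating by parts,
$$(P,\partial_xLP)=-\tfrac12\|P_\infty\|_{H^1(\R^{d-1})}^2-\tfrac12(\partial_xW,P^2),$$
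which is the second identity.
\end{proof}

The space $\K=\operatorname{span}(\Lambda_*Q_*,\partial_1Q_*,\dots,\partial_dQ_*,P)\subset X$ is invariant under $\A$, and $\A$ is nilpotent on it. Put
$$\rho_0=\Lambda_*Q_*-\frac{(P,\Lambda_*Q_*)}{(P,Q_*)}Q_*,\qquad\rho_j=\partial_jQ_*\quad(1\le j\le d).$$
The matrix of scalar products of the above basis of $\K$ with $\rho_0,\dots,\rho_d,Q_*$ is diagonal and invertible. Let $\Pi$ be the projection of $X$, with kernel $\K$, onto the functions orthogonal to $\rho_0,\dots,\rho_d,Q_*$. The next statement is proved in Appendix A.

\begin{proposition}[Decay of the linearized flow]\label{lin}
The operator $\A$ generates a strongly continuous semigroup on $X$. There is $\gamma>0$ such that for $s>0$,
$$\|\Pi e^{s\A}g\|_X\lesssim e^{-\gamma s}\min\big(\|g\|_X,\ s^{-1/2}\|g\|_{X^{-1}}\big).$$
\end{proposition}

\subsection{Description of the set $\mathcal O_p$}
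\begin{definition}
For $u_0=Q+\e_0\in H^1$, let $m_0=(\e_0,Q)/\|Q\|_{L^2}^2$. We say that $u_0\in\mathcal O_p$ if
$$0<m_0<K\sigma,\qquad\int\big(|\nabla\e_0|^2+\e_0^2\big)\big(1+e^{\min(x,1/\sigma)}\big)<K^2m_0^2.$$
\end{definition}

The weight is bounded, so $\mathcal O_p$ is open in $H^1$. For $u_0=AQ$ we have $m_0=A-1$, and the second condition holds as soon as $K^2>\int(|\nabla Q|^2+Q^2)(1+e^x)$.

\subsection{A scale invariant norm}
Fix $\varphi\in C_c^\infty(\{|z|<1,\ x>0\})$ with $\int\varphi=1$, and define
$$A_rg(z)=\int g(z+rz')\varphi(z')\,dz',\qquad[g]=\sup_{r>0,\ z\in\R^d}r^a|A_rg(z)|.$$
By H\"older's inequality,
\begin{equation}\label{static}
r^a|A_rg|\lesssim\min\big(r^\kappa\|g\|_{L^{p+1}},\ r^{-\sigma}\|g\|_{L^2}\big),\qquad\kappa=a-\frac d{p+1}=\frac{2-2\sigma}{p+1}.
\end{equation}
In particular $[g]\lesssim\|g\|_{H^1}$. We need a one-sided version of the improved Sobolev inequality (see \cite{Le}), which we prove by Hedberg's method \cite{He}.

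\begin{lemma}\label{GN}
If $\omega=\omega(x)\ge0$ is bounded and nondecreasing, then for $g\in H^1$,
$$\int|g|^{p+1}\omega\lesssim[g]^{p-1}\int|\nabla g|^2\omega.$$
\end{lemma}

\begin{proof}
By superposition we may take $\omega=\mathbf 1_{x>x_0}$ with $x_0\ge-\infty$. Let $\mathcal M$ be the maximal function of $\omega|\nabla g|$. Since $\varphi$ is supported in $\{x>0\}$, we have $|\partial_rA_rg|\lesssim\mathcal M$ on $\{x>x_0\}$. Hence $|g|\lesssim[g]r^{-a}+r\mathcal M$ almost everywhere there, for all $r>0$. Optimizing in $r$ gives $|g|^{p+1}\lesssim[g]^{p-1}\mathcal M^2$, and the maximal theorem concludes.
\end{proof}

\subsection{Setting the bootstrap}
Let
$$B=|\log\sigma|,\qquad R=\sigma^{-3/4},\qquad R_1=(\sigma B)^{-1},\qquad\Omega=(-2R,2R)^d.$$
Fix $\chi_0\in C_c^\infty((-2,2)^d)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]^d$, and put $\chi=\chi_0(\cdot/R)$. Define the bounded increasing weights
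$$\tilde\psi(x)=\frac{e^{x/10}}{1+e^{(x-R)/10}},\qquad\psi(x)=1+\int_{-\infty}^x\frac{\tilde\psi(x')\,dx'}{1+e^{(x'-R_1)/10}}.$$
The function $\log\psi'$ is concave, with slope in $(-\frac1{10},\frac1{10})$. Also $\psi\sim R_1e^{R/10}$ for $x\ge R_1$. It follows that
\begin{gather}
1+e^{\min(x,R)/10}\lesssim\psi\lesssim\min\big(1+e^{x/10},R_1e^{R/10}\big),\qquad e^{2\mu x}\lesssim\psi\ \text{ on }\Omega,\label{psi1}\\
e^{-|x|/10}\lesssim\psi'\lesssim\psi,\qquad|\psi''|\le\tfrac1{10}\psi',\qquad\psi'''\le\tfrac1{100}\psi',\label{psi2}\\
\psi'\le\tilde\psi\lesssim\psi'+\sigma B\psi,\qquad\sigma|x|\psi'\lesssim B^{-1/2}\psi'+\sigma^2\psi.\label{psi3}
\end{gather}
For the last bound, distinguish the cases $|x|\le B^{1/2}R_1$ and $|x|>B^{1/2}R_1$.

Let $u_0\in\mathcal O_p$. By the implicit function theorem, for small $t$ there are $C^1$ parameters $\lambda(t)$, $Z(t)$, with $|\lambda(0)-1|+|Z(0)|\lesssim m_0$, such that the function $\e$ defined by \eqref{dec} satisfies
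\begin{equation}\label{orth}
(w,\rho_j)=0\quad(0\le j\le d),\qquad\text{where }w=\chi\e.
\end{equation}
We use the time $s=\int_0^t\lambda^{-3}dt'$ and write
$$\ell=-\frac{\lambda_s}\lambda,\qquad c=\frac{Z_s}\lambda,\qquad b=\frac{(\e,Q)}{(P,Q_*)},\qquad\N=\int\big(|\nabla\e|^2+\lambda^2\e^2\big)\psi.$$
Since $(\Lambda Q,Q)=-\sigma\|Q\|_{L^2}^2$ and $(\nabla Q,Q)=0$, we have $(\e(0),Q)=(\e_0,Q)+O(\sigma m_0)$. Together with \eqref{psi1}, this gives
\begin{equation}\label{init}
b(0)\sim m_0\lesssim\sigma,\qquad\|w(0)\|_X^2+\N(0)\lesssim b(0)^2,\qquad[\e(0)]\lesssim\sigma.
\end{equation}
Let $[0,s^*)$ be the maximal interval on which the decomposition persists and
\begin{gather}
0<b\le B\sigma,\qquad\|w\|_X\le Bb,\qquad\lambda+b/\sigma\ge\sigma,\label{B1}\\
\N\le B^2b^2/\sigma,\qquad[\e]\le\sigma^{1/25}.\label{B2}
\end{gather}

\begin{proposition}\label{BS}
On $[0,s^*)$ we have
\begin{gather}
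b\lesssim\sigma,\qquad\|w\|_X\lesssim b,\qquad\lambda+b/\sigma\gtrsim1,\label{I1}\\
\N\lesssim b^2/\sigma,\label{I2}\\
[\e]\lesssim\sigma^{1/21}.\label{I3}
\end{gather}
Moreover $s^*=+\infty$.
\end{proposition}

The three lines are proved in Sections 3, 4 and 5 respectively. In these sections we work on $[0,s^*)$.

\section{Modulation equations}

With $L_p=-\Delta+1-f'(Q)$ and $N=f(Q+\e)-f(Q)-f'(Q)\e$, the equation for $\e$ is
\begin{equation}\label{eqe}
\e_s=\partial_xL_p\e-\partial_xN-\ell\Lambda(Q+\e)+(c-e_1)\cdot\nabla(Q+\e).
\end{equation}
Since $2<p<4$,
\begin{equation}\label{Nb}
|N|\lesssim Q^{p-2}\e^2+|\e|^p,\qquad\big|N-\tfrac12f''(Q)\e^2\big|\lesssim|\e|^3+|\e|^p.
\end{equation}

We first recover local $L^2$ bounds from the energy bound. This is where the smallness of $\e$ ahead of the core is used. Set $\bar b=B\sigma^{-1/2}b$.

\begin{lemma}\label{loc}
We have
\begin{gather}
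\|\e\|_{L^{p+1}}^{p+1}\le b^2/\sigma,\label{l1}\\
\|e^{\mu x}\e\|_{H^1(\Omega)}+\|e^{\mu x/p}\e\|_{H^1(\Omega)}+\|e^{-|z|/16}\e\|_{H^1}\lesssim\bar b,\label{l2}\\
\|e^{-|z|/8}(\e-w)\|_{H^1}\le\sigma b,\label{l3}\\
\int e^{-|z|/2}|\e|^q\lesssim B^6\sigma^{(q-2)/4}b^2\qquad(2\le q\le4).\label{l4}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{GN} and \eqref{B2} give \eqref{l1}. With \eqref{psi1} they also give
$$\int_{x>R}\big(|\nabla\e|^2+\lambda^2\e^2+|\e|^{p+1}\big)\lesssim e^{-R/10}\bar b^2.$$
We claim that
\begin{equation}\label{right}
\|\e\|_{L^2(\Omega\cap\{x>R\})}\le e^{-R/50}b.
\end{equation}
If $\lambda\ge\sigma/2$, this is immediate. Otherwise $b\ge\sigma^2/2$ by \eqref{B1}, and H\"older's inequality bounds the left side by $CR^{d/2}e^{-R/45}$, which again gives \eqref{right}.

Let $\nu\in\{\mu,\mu/p\}$. By \eqref{psi1}, $\|e^{\nu x}\nabla\e\|_{L^2(\Omega)}\lesssim\bar b$. If $g$ vanishes at $x=2R$, an integration by parts in $x$ gives $\nu\|e^{\nu x}g\|_{L^2(\Omega)}\le\|e^{\nu x}g_x\|_{L^2(\Omega)}$. Apply this to $g=\min(1,2-x/R)\e$, and use \eqref{right} and $e^{2\nu R}\le e^{R/100}$. This bounds the first two terms of \eqref{l2}. The third is bounded by the Poincar\'e inequality
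$$\int e^{-|z|/8}\e^2\lesssim\int_{|z|<1}\e^2+\int|\nabla\e|^2.$$
Since $\e=w$ for $|z|\le R$, \eqref{l3} follows. Finally, $e^{-|z|/8}\e$ is $O(Bb)$ in $L^2$ and $O(\bar b)$ in $L^6$. By interpolation the left side of \eqref{l4} is $\lesssim(Bb)^q\sigma^{-3(q-2)/4}$, and we use $b\le B\sigma$.
\end{proof}

\begin{proposition}\label{mod}
Let $\delta(s)=e^{-\gamma s/2}+\sigma^{1/13}$. Then
\begin{gather}
\|w-bP\|_X+|\ell-b|+|c-e_1|\lesssim\delta b,\label{m1}\\
|b_s-\theta b(b_c-b)|\lesssim\delta b(\sigma+b),\label{m2}\\
\frac d{ds}\|w\|_X^2+\frac\mu2\|w\|_{X^1}^2\lesssim b^2.\label{m3}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1. The equation for $w$.} Multiplying \eqref{eqe} by $\chi$, we get
\begin{equation}\label{eqw}
w_s=\A w-\ell\Lambda_*Q_*+(c-e_1)\cdot\nabla Q_*+\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal R={}&[\chi,\partial_xL_p]\e+\partial_x\big((W-f'(Q))w\big)-\chi\partial_xN\\
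&-\ell\big(\chi\Lambda(Q+\e)-\Lambda_*Q_*\big)+(c-e_1)\cdot\big(\chi\nabla(Q+\e)-\nabla Q_*\big).
\end{align*}
We estimate these terms in $X^{-1}$. The commutator is a second order operator whose coefficients are supported in $\Omega$ and are $O(1/R)$ in $C^1$. By \eqref{l2} it contributes $O(\bar b/R)=O(B\sigma^{1/4}b)$. The second term is $O(\sigma Bb)$. For the third, write $\chi\partial_xN=\partial_x(\chi N)-\chi_xN$. By \eqref{Nb}, \eqref{l2} and the embedding $H^1\subset L^2\cap L^6$, its norm is at most a constant times
\begin{multline*}
\|e^{\mu x}w\|_{L^3}\|Q^{p-2}\e\|_{L^6}+R^{-1}\bar b^2+\|e^{\mu x/p}\e\|_{L^{2p}(\Omega)}^p\\
\lesssim(Bb)^{1/2}\bar b^{3/2}+R^{-1}\bar b^2+\bar b^p\lesssim\big(B^3\sigma^{1/4}+B^{2p}\sigma^{p/2-1}\big)b.
\end{multline*}
Note that $p/2-1>1/6$. Finally, moving $\chi$ inside the derivatives,
\begin{equation}\label{jac}
\begin{split}
\|\chi\Lambda(Q+\e)-\Lambda_*Q_*\|_{X^{-1}}&+\|\chi\nabla(Q+\e)-\nabla Q_*\|_{X^{-1}}\\
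&\lesssim\sigma+R\|w\|_X+\bar b\lesssim B^2\sigma^{1/4}.
\end{split}
\end{equation}
Altogether, $\|\mathcal R\|_{X^{-1}}\lesssim\sigma^{1/7}(b+|\ell|+|c-e_1|)$.

Take the scalar product of \eqref{eqw} with each $\rho_j$. Using \eqref{orth} and $\A P=\Lambda_*Q_*$, we obtain
\begin{equation}\label{par}
|\ell-b|+|c-e_1|\lesssim\|w-bP\|_X+\sigma^{1/7}b.
\end{equation}
In particular $|\ell|+|c-e_1|\lesssim Bb$, and so $\|\mathcal R\|_{X^{-1}}\lesssim\sigma^{1/8}b$.

\emph{Step 2. A rough bound on $b_s$.} Since $L_pQ_x=0$, the scalar product of \eqref{eqe} with $Q$ is
\begin{equation}\label{eqb}
(P,Q_*)b_s=\sigma\ell\|Q\|_{L^2}^2+\ell(\e,\Lambda Q+2\sigma Q)-(c-e_1)\cdot(\e,\nabla Q)+(N,Q_x).
\end{equation}
By Step 1, \eqref{l3} and \eqref{l4}, the right side is $O(B^7\sigma b)$. Hence
\begin{equation}\label{rough}
|b_s|\le\sigma^{1/2}b.
\end{equation}

\emph{Step 3. Proof of \eqref{m1} and \eqref{m3}.} The operator $\Pi e^{s\A}$ vanishes on $\K$. Duhamel's formula for \eqref{eqw}, Proposition \ref{lin}, \eqref{init} and \eqref{rough} give
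$$\|\Pi w(s)\|_X\lesssim e^{-\gamma s}b(0)+\sigma^{1/8}\int_0^s\frac{e^{-\gamma(s-s')}}{\sqrt{s-s'}}\,b(s')\,ds'\lesssim\delta(s)b(s).$$
By \eqref{orth}, $w-\Pi w=\frac{(w,Q_*)}{(P,Q_*)}P$. By \eqref{l3}, $(w,Q_*)=(\e,Q)+O(\sigma Bb)$. Thus $\|w-bP\|_X\lesssim\delta b$, and \eqref{par} yields \eqref{m1}.

After conjugation by $e^{\mu x}$, the operator $\partial_x(1-\Delta)$ is a Fourier multiplier whose symbol has real part
\begin{equation}\label{symb}
-\mu\big(1-\mu^2+3\xi^2+|\eta|^2\big).
\end{equation}
By \eqref{m1}, all other terms on the right of \eqref{eqw} are $O(b)$ in $X^{-1}$. This proves \eqref{m3}.

\emph{Step 4. Proof of \eqref{m2}.} By \eqref{m1} and \eqref{l3}, $\|e^{-|z|/8}(\e-bP)\|_{L^2}\lesssim\delta b$. We also have $f''(Q)Q_x=\partial_xW+O(\sigma^{1/3}e^{-|z|/2})$. Since $(p-2)/4>1/12$, \eqref{Nb} and \eqref{l4} give
$$(N,Q_x)=\tfrac12b^2(\partial_xW,P^2)+O(\delta b^2).$$
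So \eqref{eqb} becomes
$$(P,Q_*)b_s=\sigma b\|Q_*\|_{L^2}^2+b^2\big[(P,\Lambda_*Q_*)+\tfrac12(\partial_xW,P^2)\big]+O\big(\delta b(\sigma+b)\big).$$
By \eqref{Pid}, this is \eqref{m2}.
\end{proof}

\begin{lemma}[The two stages]\label{stage}
The bounds \eqref{I1} hold. Let $s_1$ be the first time at which $b\ge b_c/2$, with $s_1=s^*$ if there is none. For some constant $\gamma_1>0$,
\begin{align}
\lambda(s)&\sim1,&b(s')&\lesssim e^{-\gamma_1\sigma(s-s')}b(s)&&\text{if }s'\le s<s_1,\label{st1}\\
b(s)&\sim\sigma,&\lambda(s)&\lesssim e^{-\gamma_1\sigma(s-s')}\lambda(s')&&\text{if }s_1\le s'\le s.\label{st2}
\end{align}
\end{lemma}

\begin{proof}
For $s\le B^2$, \eqref{rough} and \eqref{m1} show that $b/b(0)$, $\lambda$ and $e^{\sigma s}$ are all close to $1$. For $s\ge B^2$, Proposition \ref{mod} reads
\begin{equation}\label{late}
b_s=\theta b\big(b_c-b+O(\sigma^{1/13}(\sigma+b))\big),\qquad\ell=b\big(1+O(\sigma^{1/13})\big).
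\end{equation}
For such $s$, $b$ decreases when $b\ge2b_c$, and $b_s\ge\frac13\theta b_cb$ when $b\le b_c/2$. Hence $b\lesssim\sigma$, the second bound in \eqref{st1} holds, and $b\ge b_c/3$ after $s_1$. Consequently $\int_0^{s_1}|\ell|\,ds\lesssim1$, which completes \eqref{st1}. The formula for $\ell$ gives \eqref{st2}. The remaining bounds in \eqref{I1} follow from \eqref{m1}, \eqref{st1} and \eqref{st2}.
\end{proof}

\section{Monotonicity of the localized energy}

We now regard $\e$ as a solution of a forced gZK equation. With $G=\Delta\e+f(\e)$, equation \eqref{eqe} reads
\begin{equation}\label{eqe2}
\e_s+\ell\Lambda\e-c\cdot\nabla\e+\partial_xG=h=h_1-\partial_xh_2,
\end{equation}
where
$$h_1=-\ell\Lambda Q+(c-e_1)\cdot\nabla Q,\qquad h_2=f(Q+\e)-f(Q)-f(\e).$$
The forcing is localized: by \eqref{m1},
\begin{equation}\label{hb}
|h|\lesssim e^{-|z|/2}\Big(b+\big(1+|\e|^{p-2}\big)\big(|\e|+|\e_x|\big)\Big).
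\end{equation}
Define
$$\mathfrak e=\frac12|\nabla\e|^2-\frac{|\e|^{p+1}}{p+1}+\lambda^2\e^2,\qquad\mathcal F=\int\mathfrak e\,\psi+C_0\|w\|_X^2,$$
where $C_0$ is a large constant. The factor $\lambda^2$ gives the mass the same scaling as the energy.

\begin{proposition}[Monotonicity formula]\label{MF}
We have $\mathcal F\sim\N+\|w\|_X^2$ and
\begin{equation}\label{mono}
\frac d{ds}\Big(\frac{\mathcal F}{\lambda^{2-2\sigma}}\Big)\lesssim\frac{b^2}{\lambda^{2-2\sigma}}.
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{GN} with $\omega=\psi$ and from \eqref{B2}.

\emph{Step 1. Algebraic computation.} The Kato identities for the energy and the mass, applied to \eqref{eqe2}, give (see Appendix B for their justification)
\begin{equation}\label{kato}
\frac d{ds}\int\mathfrak e\psi+(2-2\sigma)\ell\int\mathfrak e\psi=I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
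I_1={}&-\int\Big(\tfrac12G^2+|\nabla\e_x|^2+\lambda^2|\nabla\e|^2+2\lambda^2\e_x^2+(c_1-\ell x)\mathfrak e\Big)\psi'\\
&+\int\big(\tfrac12\e_x^2+\lambda^2\e^2\big)\psi''',\\
I_2={}&\int\Big(f'(\e)\e_x^2+\frac{2p}{p+1}\lambda^2|\e|^{p+1}\Big)\psi',\\
I_3={}&\int h\big(2\lambda^2\e\psi-G\psi-\e_x\psi'\big).
\end{align*}
Let
$$\mathcal D=\int\big(G^2+|\nabla\e_x|^2+|\nabla\e|^2+\lambda^2\e^2\big)\psi'.$$
By \eqref{psi2}, $\|\e_x\sqrt{\psi'}\|_{H^1}^2\lesssim\mathcal D$. Recall that $\lambda\lesssim1$. Below, $o(1)$ tends to $0$ with $\sigma$.

\emph{Step 2. The terms $I_1$ and $I_2$.} Lemma \ref{GN} with $\omega=\tilde\psi$, together with \eqref{psi3} and \eqref{B2}, gives
$$\int|\e|^{p+1}\psi'\lesssim\sigma^{1/25}\big(\mathcal D+\sigma B\N\big)\le o(1)\mathcal D+b^2.$$
Since $|\ell|+|c_1-1|\lesssim\sigma$, \eqref{psi3} gives $|c_1-\ell x-1|\psi'\le o(1)\psi'+C\sigma^2\psi$. Also $\sigma^2\N\le b^2$ and $\psi'''\le\psi'/100$. Therefore
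$$I_1\le-\tfrac14\mathcal D+Cb^2.$$
By \eqref{l1} and the Sobolev inequality,
$$\int f'(\e)\e_x^2\psi'\lesssim\|\e\|_{L^{p+1}}^{p-1}\|\e_x\sqrt{\psi'}\|_{L^{p+1}}^2\le o(1)\mathcal D.$$
Hence $I_2\le o(1)\mathcal D+Cb^2$.

\emph{Step 3. The term $I_3$.} We have $I_3\le\frac18\mathcal D+C\int h^2\psi^2/\psi'$, and $\psi^2/\psi'\lesssim e^{3|x|/10}$. Define $q\in(2,6)$ by $\frac1q=\frac12-\frac{p-2}{p+1}$. By \eqref{hb} and H\"older's inequality,
\begin{align*}
\int\frac{h^2\psi^2}{\psi'}&\lesssim b^2+\|e^{-|z|/8}\e\|_{H^1}^2+\|\e\|_{L^{p+1}}^{2(p-2)}\Big(\|e^{-|z|/8}\e\|_{L^q}^2+\|\e_x\sqrt{\psi'}\|_{L^q}^2\Big)\\
&\lesssim b^2+\|w\|_{X^1}^2+o(1)\mathcal D,
\end{align*}
where we used \eqref{l1} and \eqref{l3}.

The right side of \eqref{kato} is thus at most $C(b^2+\|w\|_{X^1}^2)$. Add $C_0$ times \eqref{m3}, with $C_0$ large, and note that $|\ell|\|w\|_X^2\lesssim b^2$. We obtain $\mathcal F_s+(2-2\sigma)\ell\mathcal F\lesssim b^2$, which is \eqref{mono}.
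\end{proof}

\begin{proof}[Proof of \eqref{I2}]
By Lemma \ref{stage}, for all $s'\le s$,
$$\Big(\frac{\lambda(s)}{\lambda(s')}\Big)^{2-2\sigma}b(s')^2\lesssim e^{-\gamma_1\sigma(s-s')}b(s)^2.$$
Integrating \eqref{mono} and using $\mathcal F(0)\lesssim b(0)^2$, we get $\mathcal F(s)\lesssim b(s)^2/\sigma$.
\end{proof}

\section{Control of the scale invariant norm}

We prove \eqref{I3}. Let $r_1=\sigma^{-2/5}$. Scales below $r_1$ are controlled by the energy, and averages on larger scales hardly change in time.

\emph{Small scales.} By \eqref{static}, \eqref{l1} and \eqref{I1}, for $r\le r_1$,
\begin{equation}\label{small}
r^a|A_r\e|\lesssim r_1^\kappa\sigma^{\frac1{p+1}}\le\sigma^{\frac1{5(p+1)}}\le\sigma^{1/21}.
\end{equation}

\emph{Large scales.} Fix a radius $\rho>0$ and a point $z_0$ in the original variables, and set
$$r(s)=\frac\rho{\lambda(s)},\qquad\Phi(s)=r(s)^a\big(A_{r(s)}\e(s)\big)\Big(\frac{z_0-Z(s)}{\lambda(s)}\Big).$$
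We must bound $\Phi(s)$ when $r(s)>r_1$. Let $s_2$ be the last time before $s$ at which $r=r_1$, with $s_2=0$ if there is none. Then $r\ge r_1$ on $[s_2,s]$, and $|\Phi(s_2)|\lesssim\sigma^{1/21}$ by \eqref{small} or \eqref{init}.

When $\Phi$ is differentiated, the scaling and translation terms of \eqref{eqe2} cancel. Thus $\Phi_s$ is a value of $r^aA_r(h_1-\partial_xh_2-\partial_xG)$. We have $|h_2|\lesssim Q(|\e|+|\e|^3)$, so $\|h_1\|_{L^1}+\|h_2\|_{L^1}\lesssim b$ by \eqref{m1}, \eqref{l3} and \eqref{l4}. Move all derivatives onto $\varphi$ and apply H\"older's inequality. Since $pa=a+2$, this gives
$$|\Phi_s|\lesssim r^{\kappa-3}\|\e\|_{L^{p+1}}+r^{p\kappa-3}\|\e\|_{L^{p+1}}^p+r^{a-d}b.$$
Here $p\kappa<2$ and $d-a\ge1$, and $\|\e\|_{L^{p+1}}\le\sigma^{\frac1{p+1}}(b/\sigma)^{\frac2{p+1}}$ by \eqref{l1}.

For $\alpha,k\in[\frac13,3]$ we have
$$\int_{s_2}^s(b/\sigma)^\alpha r^{-k}\,ds'\lesssim\sigma^{-1}r_1^{-k}.$$
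Indeed, before $s_1$ we use $r\ge r_1$ and the exponential growth of $b$ in \eqref{st1}. After $s_1$ we use $b\lesssim\sigma$ and the exponential growth of $r$ given by \eqref{st2}. Since $r_1^\kappa\sigma^{1/(p+1)}\le1$, we conclude that
$$\int_{s_2}^s|\Phi_s|\,ds'\lesssim\sigma^{-1}r_1^{-3}+r_1^{-1}\lesssim\sigma^{1/5}.$$
This proves \eqref{I3}.

\section{The self-similar dynamics}

\subsection{Closing the bootstrap}
It remains to show that $s^*=\infty$. Suppose that $s^*<\infty$. By \eqref{m1} and \eqref{rough}, the functions $\log\lambda$, $Z$ and $\log b$ have finite limits at $s^*$. By \eqref{I2}, $u$ stays bounded in $H^1$, so it extends past the corresponding time. By \eqref{jac}, the Jacobian of the conditions \eqref{orth} with respect to $(\lambda,Z)$ is invertible there, so the decomposition extends too. Finally, \eqref{I1}--\eqref{I3} strictly improve \eqref{B1}--\eqref{B2}, and all these quantities are continuous in time. This contradicts the maximality of $s^*$ and proves Proposition \ref{BS}.

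\subsection{Proof of Theorem \ref{MT}}
The bound on $\e$ follows from \eqref{I1}, \eqref{I2} and \eqref{l1}. In particular
\begin{equation}\label{norms}
\|\nabla u(t)\|_{L^2}\sim\lambda(t)^{\sigma-1},\qquad\|u(t)\|_{L^{p+1}}\sim\lambda(t)^{-\kappa}.
\end{equation}

\emph{Step 1. Finite time blow-up and its rate.} By \eqref{st1} and $b\lesssim\sigma$, the time $s_1$ is finite. By \eqref{st2}, $\lambda$ tends to $0$ exponentially in $s$, so $\int_0^\infty\lambda^3ds<\infty$. By \eqref{norms} this integral is the blow-up time $T$. From \eqref{late} we get $\ell=b_c(1+O(\sigma^{1/13}))$ for large $s$. Since $(\lambda^3)_t=-3\ell$, integration from $t$ to $T$ gives \eqref{rate}. For later use, we note that for $t$ near $T$,
\begin{equation}\label{int}
\int_t^T\lambda^{-k}dt'\lesssim\sigma^{-1}\lambda(t)^{3-k}\qquad(0\le k\le2).
\end{equation}

\emph{Step 2. The blow-up point.} We have $|Z_t|=|c|\lambda^{-2}\lesssim\lambda^{-2}$. By \eqref{int}, $Z(T)$ exists and $|Z(T)-Z(t)|\lesssim\lambda(t)/\sigma$.

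\emph{Step 3. Strong convergence.} Let $P_n$ be the Littlewood--Paley projection to frequencies of size $n\gg1$, and define $t_n$ by $\lambda(t_n)=1/n$. For $t\le t_n$, \eqref{norms} gives $\|P_nu(t)\|_{L^2}\lesssim n^{-\sigma}$. By Bernstein's inequality from $L^{(p+1)/p}$ to $L^2$,
$$\|P_n\partial_xf(u)\|_{L^2}\lesssim n^{3-p\kappa-\sigma}\lambda^{-p\kappa}.$$
Duhamel's formula on $[t_n,t]$ and \eqref{int} then give $\sup_{t<T}\|P_nu(t)\|_{L^2}\lesssim\sigma^{-1}n^{-\sigma}$. The same estimate shows that the projection of $u(t)$ to any bounded set of frequencies converges in $L^2$ as $t\to T$. This proves (3).

\emph{Step 4. The singularity of $u^*$.} Given a small $\rho$, choose $t$ with $\lambda(t)=\sigma^2\rho$, and let $\phi=\chi_0((z-Z(T))/\rho)$. By Step 2, $\phi=1$ on the ball $|z-Z(t)|<\lambda(t)$. With \eqref{l1} and H\"older's inequality, this gives
$$\lambda(t)^{2\sigma}\lesssim\int u(t)^2\phi\le C_p\lambda(t)^{2\sigma}.$$
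Kato's identity for the mass and \eqref{norms} give, on $[t,T)$,
\begin{align*}
\Big|\frac d{dt'}\int u^2\phi\Big|&\lesssim\frac1\rho\int\big(|\nabla u|^2+|u|^{p+1}\big)+\frac1{\rho^3}\int_{\operatorname{supp}\phi}u^2\\
&\lesssim\rho^{-1}\lambda^{2\sigma-2}+\rho^{2\sigma+2\kappa-3}\lambda^{-2\kappa}.
\end{align*}
By \eqref{int}, the integral of the right side over $[t,T)$ is $O(\sigma\lambda(t)^{2\sigma})$. Hence $\int|u^*|^2\phi$ is comparable to $\rho^{2\sigma}$, with constants depending on $p$. This proves \eqref{sing}. If $u^*$ were in $L^{d/a}$, H\"older's inequality would make the middle term of \eqref{sing} tend to $0$ with $\rho$. Since $\dot H^\sigma\subset L^{d/a}$, the proof of Theorem \ref{MT} is complete. \qed

\appendix
\section{Proof of Proposition \ref{lin}}

The main point is to exclude nonzero imaginary eigenvalues. We use a Rellich type argument, based on analytic continuation along the complex characteristic variety. This idea is classical for Schr\"odinger operators, see for instance \cite{KV}. The coordinates of Step 3 are those which symmetrize the ZK equation in \cite{GH}.

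\subsection*{Step 1. Reduction to eigenvalues}
Let $\A_0=\partial_x(1-\Delta)$. By \eqref{symb}, $e^{s\A_0}$ has norm at most $e^{-\mu s/2}$ on $X$, and norm $O(s^{-1/2})$ from $X^k$ to $X^{k+1}$. The equation
$$e^{s\A}=e^{s\A_0}-\int_0^se^{(s-s')\A_0}\,\partial_x\,We^{s'\A}\,ds'$$
therefore defines a strongly continuous semigroup on $X$. For $s\le1$ it has norm $O(s^{-1/2})$ from $X^{-1}$ to $X$ and from $X$ to $X^1$. Multiplication by $W$ is compact from $X^1$ to $X$, so $e^{s\A}-e^{s\A_0}$ is compact.

Since $\K$ is invariant, $\Pi e^{s\A}=\Pi e^{s\A}\Pi$ is a semigroup on $\Pi X$. Its essential spectral radius is less than $1$ for $s>0$. Such a semigroup decays exponentially unless its generator has an eigenvalue with nonnegative real part \cite[Section V.3]{EN}. So it suffices to prove:
\begin{equation}\label{goal}
g\in X,\quad\re\zeta\ge0,\quad\A g-\zeta g\in\K\quad\Longrightarrow\quad g\in\K.
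\end{equation}

\subsection*{Step 2. The case $\zeta=0$}
We may take $g$ real. Since $(\A g,Q_*)=0$, the function $\A g$ has no component along $P$. After subtracting multiples of $P$ and $\Lambda_*Q_*$ from $g$, we have $\A g=v\cdot\nabla_yQ_*$ for some $v\in\R^{d-1}$. The operator $\partial_x$ is injective on every $X^k$, so $Lg=-\int_x^\infty v\cdot\nabla_yQ_*\,dx'$. Taking the scalar product with $v\cdot\nabla_yQ_*\in\ker L$ gives
$$\int\Big(\int_\R v\cdot\nabla_yQ_*\,dx\Big)^2dy=0.$$
Hence $v=0$ and $Lg=0$. Then $g=(1-\Delta)^{-1}(Wg)\in H^2$, and $g\in\K$ by \eqref{Lfacts}.

\subsection*{Step 3. Fourier representation for $\zeta\ne0$}
Now $\A-\zeta$ is invertible on $\K$, so we may assume that $\A g=\zeta g$. We must show that $g=0$. Write $\zeta=i\omega$ with $\im\omega\le0$. From here on, constants may depend on $\omega$.

Let $H=Wg$. Since $W\lesssim e^{-4|z|/3}$, we have $e^{5|z|/4}H\in L^2$. So $\widehat H(k)=\int e^{-ik\cdot z}H$ is holomorphic in the tube
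$$\mathcal T=\{k=(\xi,\eta)\in\mathbb C^d:\ |\im k|<5/4\}.$$
On $\im k=\mu e_1$ the eigenvalue equation reads
\begin{equation}\label{rep}
\widehat g=\frac{\xi\widehat H}D=\Big(1+\frac\omega D\Big)\frac{\widehat H}{1+k\cdot k},\qquad D(k)=\xi(1+k\cdot k)-\omega.
\end{equation}
Introduce
$$\alpha=\xi+\frac{\eta_1}{\sqrt3},\qquad\beta=\xi-\frac{\eta_1}{\sqrt3},\qquad z_\pm=\frac{x\pm\sqrt3y_1}2.$$
Then $k\cdot z=\alpha z_++\beta z_-+\eta_2y_2$, where $\eta_2$ and $y_2$ are omitted if $d=2$. Moreover
$$2D=\pi(\alpha)+\pi(\beta)-2\omega,\qquad\pi(\alpha)=\alpha^3+m\alpha,\qquad m=1+\eta_2^2.$$
For real $\eta_2$ we have
\begin{equation}\label{imk}
|\im k|^2=(\im\alpha)^2+(\im\beta)^2-\im\alpha\im\beta.
\end{equation}
If in addition $\im\alpha,\im\beta\in[0,\mu]$, then
\begin{equation}\label{imD}
2\im D\ge\tfrac12(\im\alpha+\im\beta)-2\im\omega.
\end{equation}
Formula \eqref{rep} holds for $\im\alpha=\im\beta=\mu$. By the Paley--Wiener theorem, $(\im\alpha,\im\beta)$ can be moved along any segment of $[0,\mu]^2$ on which the right side of \eqref{imD} stays positive.

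\subsection*{Step 4. The case $\re\zeta>0$}
We can move to real $k$, and \eqref{rep} shows that $g\in H^2$. Multiplying $\partial_xLg=\zeta g$ by $\overline{Lg}$ and taking real parts gives $\int\bar g\,Lg=0$. Multiplying by $Q_*$ gives $(g,Q_*)=0$. By \eqref{Lfacts}, $\re g$ and $\im g$ minimize the form of $L$ on the orthogonal complement of $Q_*$. Hence $Lg\in\mathbb CQ_*$ and $g\in\K$. Since $\A$ is nilpotent on $\K$, $g=0$.

In the remaining steps, $\omega$ is real and nonzero, and $\mathcal Z=\{D=0\}\subset\mathbb C^d$.

\subsection*{Step 5. Vanishing at the real points of $\mathcal Z$}
For real $\eta$, the cubic $D(\cdot,\eta)$ has one real root $\xi_0(\eta)$, which has the sign of $\omega$. Its other roots satisfy $|\im\xi|\ge1$. By Plancherel's theorem, the real number $\int W|g|^2=\int g\overline H$ is a positive multiple of
$$\int_{\R^{d-1}}\int_{\im\xi=\mu}\frac{\xi\,\widehat H(\xi,\eta)\overline{\widehat H(\bar\xi,\eta)}}{D(\xi,\eta)}\,d\xi\,d\eta.$$
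The complex conjugate of this expression is the same integral over $\im\xi=-\mu$. The two are equal, so the residue theorem gives
$$\int_{\R^{d-1}}\frac{\xi_0\,|\widehat H(\xi_0,\eta)|^2}{1+3\xi_0^2+|\eta|^2}\,d\eta=0.$$
Thus $\widehat H=0$ on $\mathcal Z\cap\R^d$.

\subsection*{Step 6. Vanishing near a complex point}
On $\mathcal Z$ we have $\xi\ne0$. So $\nabla D=0$ at a point of $\mathcal Z$ would force $\eta=0$ and $\xi=\pm i/\sqrt3$, which is impossible for real $\omega$. Hence $\mathcal Z$ is a complex manifold. Near a real point it is a graph over $\eta$. By Step 5 and the identity theorem, $\widehat H$ vanishes on every component of $\mathcal Z\cap\mathcal T$ that contains a real point.

Let $\beta_0$ be the real root of $\beta^3+\beta=2\omega$. We claim that such a component contains the point
$$k_0:\qquad\alpha=i,\quad\beta=\beta_0,\quad\eta_2=0.$$
Take $\eta_2=0$. On the strip $|\im\beta|\le1/\sqrt3$ we have $\re\pi'>0$ except at two points, so $\pi$ is injective there. It is proper, and $|\im\pi|\ge\frac2{3\sqrt3}$ on the boundary. Hence it has a continuous inverse, with values in this strip, on the set of complex numbers whose imaginary part is at most $\frac2{3\sqrt3}$ in modulus. For $t\in[0,1]$ set
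$$\alpha(t)=it,\qquad\beta(t)=\pi^{-1}\big(2\omega-it(1-t^2)\big).$$
This is a path in $\mathcal Z$ from a real point to $k_0$. The number $v=-\im\beta(t)$ lies in $[0,1/\sqrt3]$ and satisfies $v(1-v^2)\le t(1-t^2)$, that is,
$$(t-v)(1-t^2-tv-v^2)\ge0.$$
If $v<t$ this gives $t^2+tv+v^2\le1$. If $v\ge t$ the same bound follows from $3v^2\le1$. By \eqref{imk}, $|\im k|\le1$ along the path. The claim follows, and $\widehat H$ vanishes on $\mathcal Z$ near $k_0$.

\subsection*{Step 7. Superexponential decay and conclusion}
By Step 3, \eqref{rep} holds for $\im\alpha=\mu$ and $n=(\beta,\eta_2)$ real. For real $n$, the roots of $D$ in $\alpha$ are a real number $\alpha_0$ and
$$\alpha_\pm=-\frac{\alpha_0}2\pm i\vartheta,\qquad\vartheta=\Big(1+\eta_2^2+\frac34\alpha_0^2\Big)^{1/2}.$$
The map $n\mapsto(\alpha_0,\eta_2)$ is a real analytic diffeomorphism of $\R^{d-1}$, so the sublevel sets of $\vartheta$ are connected. We have
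$$\frac\xi D=\sum_{j\in\{0,+,-\}}\frac{r_j}{\alpha-\alpha_j},\qquad r_j=\frac{\alpha_j+\beta}{\pi'(\alpha_j)},\qquad|r_j|\lesssim\frac1\vartheta.$$
Indeed $|\alpha_j|\le2\vartheta$ and $|\pi'(\alpha_j)|\ge\vartheta^2$. Also $|\beta+\alpha_0|\le2|\omega|$, because $\pi(\beta)-\pi(-\alpha_0)=2\omega$ and $\pi'\ge1$ on $\R$.

Let $\tilde g(t,n)$ and $\tilde H(t,n)$ be the Fourier transforms in $(z_-,y_2)$ at $z_+=t$. Then $\tilde g=\sum_jr_jg_j$, where
\begin{equation}\label{gj}
g_j(t)=-i\int_t^\infty e^{i\alpha_j(t-t')}\tilde H(t',n)\,dt'\qquad(j=0,-)
\end{equation}
and
$$g_+(t)=i\int_{-\infty}^te^{i\alpha_+(t-t')}\tilde H(t',n)\,dt'.$$

Set $I(\tau)=\|e^{\tau z_++|z|/4}H\|_{L^2}$. Since $|z_+|\le|z|$, $I(1)$ is finite. Suppose that $I(\tau)<\infty$ for some $\tau\ge1$. Then $n\mapsto\widehat H(\alpha_+(n),n)$ is real analytic on the connected open set $\{\vartheta<\tau+\frac14\}$. By Step 6 it vanishes near $(\beta_0,0)$, so it vanishes on this whole set. Hence $g_+$ is also given by \eqref{gj} when $\vartheta\le\tau$. For all $j$ and $n$ we obtain
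$$e^{\tau t}|g_j(t)|\le\int_\R e^{-|\tau-\im\alpha_j||t-t'|}e^{\tau t'}|\tilde H|\,dt'\lesssim\frac{\|e^{\tau t'+|t'|/4}\tilde H(t',n)\|_{L^2_{t'}}}{(1+|\tau-\im\alpha_j|)^{1/2}}.$$
Either $\vartheta\ge\tau/2$, and then $|r_j|\lesssim1/\tau$, or $\tau-\im\alpha_j\ge\tau/2$. Plancherel's theorem in $n$ therefore gives
$$\sup_te^{\tau t}\|g\|_{L^2(\{z_+=t\})}\lesssim\tau^{-1/2}I(\tau).$$
Using $H=Wg$ and $W\lesssim e^{-4|z|/3}$ once more, we find
$$I(\tau)+I(\tau+\tfrac12)\lesssim\|e^{\tau z_+-|z|/2}g\|_{L^2}\lesssim\tau^{-1/2}I(\tau),$$
with constants independent of $\tau$. By induction $I(\tau)$ is finite for $\tau=1,\frac32,2,\dots$. For large $\tau$ the same inequality forces $I(\tau)=0$. Hence $g=0$, and \eqref{goal} is proved. \qed

\section{The Cauchy problem}

Since $p$ is not an integer, we include the local theory. See \cite{LR} for related results when $d=3$ and $p=7/3$.

Let $U(t)=e^{-t\partial_x\Delta}$ and $T<1$. We use the following linear estimates:
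\begin{gather}
\|\nabla U(t)g\|_{L^\infty_xL^2_{yT}}+\|U(t)g\|_{L^6_TL^3_z}\lesssim\|g\|_{L^2},\label{C1}\\
\Big\|\nabla^2\int_0^tU(t-t')F(t')\,dt'\Big\|_{L^\infty_xL^2_{yT}}\lesssim\|F\|_{L^1_xL^2_{yT}},\label{C2}\\
\|U(t)g\|_{L^2_xL^\infty_{yT}}\lesssim_k\|g\|_{H^k}\qquad\text{for }k>k_d,\quad k_2=\tfrac34,\ k_3=1.\label{C3}
\end{gather}
The two smoothing estimates are proved in \cite[Section 3]{RV}, by an argument which does not depend on the number of transverse variables. Estimate \eqref{C3} is due to \cite{Fa} for $d=2$ and to \cite{RV} for $d=3$. For $d=2$, the Strichartz estimate in \eqref{C1} follows from the $L^9_tL^3_z$ bound of \cite{LP}. For $d=3$, integrating first in $\eta$ shows that each dyadic piece in $\xi$ of the kernel of $U(t)$ is $O(|t|^{-1})$. One then uses the $TT^*$ argument and the Littlewood--Paley inequality in $x$.

Let $q=\frac32(p-1)>2$ and $r=6(p-1)$. On each frequency block, interpolate \eqref{C3} with the trivial $L^2_{zT}$ bound and with Bernstein's $L^\infty$ bound. This controls $U(t)g$ in $L^q_xL^r_{yT}$ with any loss of derivatives larger than
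$$k_d\Big(\frac2q-\frac2r\Big)+\frac d2\Big(1-\frac2q\Big).$$
At $p=p_*$ this number is $\frac{17}{24}$ if $d=2$ and $\frac34$ if $d=3$. So for $p$ near $p_*$ we have $\|U(t)g\|_Y\lesssim\|g\|_{H^1}$, where
$$\|u\|_Y=\|u\|_{L^\infty_TH^1}+\|\nabla u\|_{L^6_TL^3_z}+\|u\|_{L^q_xL^r_{yT}}+\|\nabla^2u\|_{L^\infty_xL^2_{yT}}.$$
Moreover
$$\Big\|\int_0^tU(t-t')\partial_xF\,dt'\Big\|_Y\lesssim\|F\|_{L^1_xL^2_{yT}}+\|\partial_xF\|_{L^1_xL^2_{yT}}.$$
For the first component of the norm this is the dual smoothing estimate, and for the last it is \eqref{C2}. For the other two we combine the dual smoothing estimate with the Christ--Kiselev lemma in mixed norms (see \cite{MR}). It applies because all exponents on the left exceed $2$ and those on the right are at most $2$.

By H\"older's inequality,
$$\big\||u|^{p-1}(|u|+|u_x|)\big\|_{L^1_xL^2_{yT}}\le\|u\|_{L^q_xL^r_{yT}}^{p-1}\big\||u|+|u_x|\big\|_{L^3_{zT}}\lesssim T^{1/6}\|u\|_Y^p.$$
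Since $p>2$, differences are estimated in the same way. The contraction principle gives a unique solution in $Y\cap C([0,T],H^1)$, depending continuously on $u_0$, with $T$ bounded below in terms of $\|u_0\|_{H^1}$.

Finally we justify the Kato identities. Let $v$ be either $u$, or the function $\e$ written in the original variables. On compact time intervals $v\in Y$, and $v_t+\partial_x\Delta v$ and $\partial_xf(v)$ belong to $L^1_xL^2_{yT}$. The functions $v$, $\nabla v$, $\nabla^2v$ and $f(v)$ belong to the dual space $L^\infty_xL^2_{yT}$. We may therefore write the identities for spatial mollifications of $v$ and pass to the limit. This yields \eqref{kato}, the localized mass identity and the conservation laws.

\end{document}
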